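\documentclass[a4paper,11pt]{article}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}[section]

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\mathbin{\sharp}}

\begin{document}

\title{A proof of Ozawa's conjecture on weakly coarse bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

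\maketitle

\begin{abstract}
A bimodule is weakly coarse when its two actions are jointly continuous for the minimal tensor norm. Ozawa conjectured in 2006 that, over a free group factor, the third tensor power of a nonzero weakly coarse bimodule is never disjoint from the coarse bimodule. We prove a stronger statement: over any II$_1$ factor with positive $1$-bounded entropy, the Connes tensor product of two nonzero weakly coarse bimodules contains infinitely many copies of the coarse bimodule. It follows that the tensor product of any two tempered representations of a nonabelian free group contains the regular representation with infinite multiplicity.
\end{abstract}

MSC: 46L10; 46L54; 22D10.

\section{Introduction}

Let $P$, $M$ and $Q$ be von Neumann algebras with separable preduals, each equipped with a faithful normal tracial state $\tau$. A $P$-$M$-bimodule is a separable Hilbert space with commuting normal unital actions of $P$ on the left and of $M$ on the right. The \emph{coarse} bimodule is $L^2(P)\otimes L^2(M)$, with the actions $a(\xi\otimes\eta)y=a\xi\otimes\eta y$. We write $\odot$ for the algebraic tensor product and $\otimes_M$ for the Connes tensor product over $M$.

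This note compares the following two properties.

\begin{defn}
A $P$-$M$-bimodule $\cH$ is \emph{weakly coarse} if the representation of $P\odot M^{op}$ on $\cH$ is continuous for the minimal tensor norm, or equivalently if $\cH$ is weakly contained in the coarse bimodule. It is \emph{singular} if there is no nonzero bounded bimodular map from $\cH$ to the coarse bimodule.
\end{defn}

Weakly coarse bimodules are the analogues of tempered representations of groups. They are a basic ingredient of spectral gap arguments; see \cite{GJKP26, Pet26, Pop25} for examples and recent uses. A bimodule can have both properties at once, as does $L^2(M)\otimes_A L^2(M)$ for any diffuse amenable subalgebra $A\subset M$. Ozawa predicted that, for free group factors, this cannot persist under tensor powers.

\begin{conj}[Ozawa, \cite{AIM06}]\label{conj}
Let $M=L(\F_n)$ with $n\geq 2$, and let $\cH$ be a nonzero weakly coarse $M$-$M$-bimodule. Then $\cH\otimes_M\cH\otimes_M\cH$ is not singular.
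\end{conj}

The closest earlier results concern the example above, for which the question is one about the $A$-$A$-bimodule $L^2(M)$. Voiculescu \cite[Corollary 7.6]{Voi96} showed that this bimodule is not singular when $A$ is abelian, and Hayes \cite{Hay18} extended this to amenable $A$. Restrictions on its multiplicity go back to Dykema \cite{Dyk97} and to Ge and Popa \cite{GP98}. More recently, Popa \cite{Pop25} found coarse sub-bimodules in weakly coarse ones under an additional assumption, called compressibility. We know of no earlier result on the tensor powers of an arbitrary weakly coarse bimodule.

The same example shows that at least two tensor factors are needed. We prove that two are enough, that they may be different, and that their product contains the whole coarse bimodule infinitely often. The only property of $L(\F_n)$ that we use is the positivity of the $1$-bounded entropy $h$ of Jung and Hayes \cite{Jun07, Hay18}, whose definition is given in Section 2.

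\begin{thm}\label{thm:main}
Let $M$ be a II$_1$ factor with $h(M)>0$, and let $P$ and $Q$ be Connes embeddable. Let $\cH$ be a weakly coarse $P$-$M$-bimodule on which $P$ acts faithfully, and $\cK$ a weakly coarse $M$-$Q$-bimodule on which $Q$ acts faithfully. Then $\cH\otimes_M\cK$ contains
$$\big(L^2(P)\otimes L^2(Q)\big)^{\oplus\infty}.$$
In particular, if $\cH$ is a nonzero weakly coarse $M$-$M$-bimodule, then its $k$-th Connes tensor power contains $(L^2(M)\otimes L^2(M))^{\oplus\infty}$ for every $k\geq 2$, and Conjecture \ref{conj} is true.
\end{thm}

One has $h(L(\F_n))=\infty$ for $2\leq n\leq\infty$ \cite{Hay18}. The hypothesis $h(M)>0$ also holds for every nonamenable subfactor of a free group factor, by the solution of the Peterson--Thom conjecture \cite{Hay22, BC22, BC23}; see \cite{HJK23}. Nonamenability alone would not be enough, since the conclusion fails for all tensor powers when $M$ has a Cartan subalgebra (Remark \ref{rmk:cartan}).

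The earlier entropy arguments start from the fact that an amenable subalgebra has essentially one microstate. A general weakly coarse bimodule comes with no such subalgebra. We instead fix matrix models of the outer algebras $P$ and $Q$, and attach every microstate of $M$ to them by two rectangular Gaussian matrices. This bounds the entropy of $M$ by the size of the coarse part of $\cH\otimes_M\cK$ (Section 2). The bound does not depend on $P$ and $Q$, and the statement on multiplicity follows by cutting down and amplifying these two algebras (Section 3).

Recall that a unitary representation of a countable group $G$ is \emph{tempered} if it is weakly contained in the regular representation $\lambda_G$. Theorem \ref{thm:main} has the following consequence.

\begin{cor}\label{cor:groups}
Let $G=\F_n$ with $2\leq n\leq\infty$, or more generally let $G$ be a countable group such that $L(G)$ is a II$_1$ factor with $h(L(G))>0$. If $\pi$ and $\pi'$ are nonzero tempered representations of $G$, then $\pi\otimes\pi'$ contains $\lambda_G^{\oplus\infty}$.
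\end{cor}

\section{An entropy estimate}

The aim of this section is to count microstates of $M$ using vectors of $\cH\otimes_M\cK$. We first fix the notation.

We refer to \cite{Pop86, AD95} for the general theory of bimodules. We use the standard facts that weak coarseness passes to sub-bimodules, direct sums, conjugates and matrix amplifications, and that a Connes tensor product is weakly coarse as soon as one of its two factors is. Inner products are linear in the first variable.

A vector $\xi$ in a $P$-$M$-bimodule has left and right \emph{densities} $d_\xi\in L^1(P)_+$ and $e_\xi\in L^1(M)_+$, defined by
$$\langle a\xi,\xi\rangle=\tau(a\,d_\xi),\qquad \langle \xi y,\xi\rangle=\tau(e_\xi\, y)\qquad (a\in P,\ y\in M).$$
We call $\xi$ \emph{subtracial} if $d_\xi\leq 1$ and $e_\xi\leq 1$. Subtracial vectors $\xi$ in a $P$-$M$-bimodule and $\eta$ in an $M$-$Q$-bimodule determine completely positive maps $\phi_\xi:P\to M$ and $\psi_\eta:Q\to M$ by
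$$\tau(\phi_\xi(a)y)=\langle a\xi y,\xi\rangle,\qquad \tau(y\,\psi_\eta(c))=\langle y\eta c,\eta\rangle .$$
By the definition of the Connes tensor product, for $x\in M$, $a\in P$ and $c\in Q$ we have
\begin{equation}\label{eq:fusion}
\big\langle a(\xi\otimes_M x\eta)c,\ \xi\otimes_M x\eta\big\rangle=\tau\big(x^*\phi_\xi(a)\,x\,\psi_\eta(c)\big).
\end{equation}

Let $\cL$ be a $P$-$Q$-bimodule and put $\cN=P\,\bar\otimes\,Q^{op}$, so that the coarse bimodule is $L^2(\cN)$. The action of $P\odot Q^{op}$ on $\cL$ is written $(a\otimes c)\act\zeta=a\zeta c$. There is a unique decomposition $\cL=\cL_c\oplus\cL_s$ in which $\cL_c$ embeds in $L^2(\cN)^{\oplus\infty}$ and $\cL_s$ is singular. In particular, $\cL_c$ is a normal $\cN$-module. For $\zeta=\zeta_c+\zeta_s\in\cL$, let $s(\zeta)$ be the smallest projection of $\cN$ that fixes $\zeta_c$, and set
$$D(\zeta):=(\tau\otimes\tau)(s(\zeta))=\dim_{\cN}\overline{\cN\zeta_c}.$$

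On square matrices, $\tr$ is the normalized trace and $\|\cdot\|_p$ are the associated norms. Let $x=(x_1,\dots,x_n)$ and $x'$ be finite tuples of self-adjoint elements of $M$ of norm less than $1$. The microstate space $\Gamma(x:x';\ell,\gamma,N)$ consists of the $n$-tuples $X$ of self-adjoint $N\times N$ contractions for which there is a tuple $X'$ of self-adjoint $N\times N$ contractions satisfying
$$|\tr w(X,X')-\tau(w(x,x'))|<\gamma$$
for all words $w$ of length at most $\ell$. For a set $\Omega$ of such tuples, let $\Cov_\eps(\Omega)$ be the least cardinality of a subset $\Omega_0\subset\Omega$ with the following property: for every $X\in\Omega$ there are $Y\in\Omega_0$ and a unitary $u$ with $\max_i\|uX_iu^*-Y_i\|_2\leq\eps$. Put
$$h_\eps(x:M):=\inf_{x',\ell,\gamma}\ \limsup_{N\to\infty}\frac1{N^2}\log \Cov_\eps\big(\Gamma(x:x';\ell,\gamma,N)\big).$$
The \emph{$1$-bounded entropy} is $h(M):=\sup_{x,\eps}h_\eps(x:M)$. This is the definition by unitary orbits from the appendices of \cite{Hay18, HJK23}, with all self-adjoint elements of norm less than $1$ taken as generators. If $h(M)>0$, then $M$ is Connes embeddable and is not amenable \cite[Section 2.2]{HJK23}.

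We can now state the estimate.

\begin{thm}\label{thm:estimate}
Let $P$ and $Q$ be Connes embeddable, let $\cH$ be a weakly coarse $P$-$M$-bimodule, and let $\cK$ be a weakly coarse $M$-$Q$-bimodule. Let $0<\eps<1$, and let $\xi\in\cH$ and $\eta\in\cK$ be subtracial vectors with $\|\xi\|^2\geq 1-\eps^2$ and $\|\eta\|^2\geq 1-\eps^2$. Then for every tuple $x=(x_1,\dots,x_n)$ as above, with the convention $x_0=1$,
$$h_{128\eps}(x:M)\leq \frac{32\log(3/\eps)}{\eps^4}\sum_{i=0}^n D(\xi\otimes_M x_i\eta).$$
\end{thm}

The proof needs three lemmas. The first is a standard approximation argument; compare \cite{ADH90}. By an \emph{algebraic vector} we mean an element of $(P\odot M)^{\oplus k}$ for some finite $k$, viewed in the corresponding multiple of the coarse bimodule.

\begin{lem}\label{lem:approx}
Let $\xi$ be a vector in a $P$-$M$-bimodule $\cH$.
\begin{enumerate}
\item[(i)] Let $f(\lambda)=\min(1,\lambda^{-1/2})$, with $f(0)=1$. The vector $\xi^\flat:=f(d_\xi)\,\xi\, f(e_\xi)$ is subtracial, and for all positive contractions $d\in P$ and $e\in M$,
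$$\|\xi^\flat-\xi\|\leq\|d_\xi-d\|_1^{1/2}+\|e_\xi-e\|_1^{1/2}.$$
\item[(ii)] If $\cH$ is weakly coarse and $\xi$ is subtracial, there is a net of subtracial algebraic vectors $U$ such that $\langle aUy,U\rangle\to\langle a\xi y,\xi\rangle$ for all $a\in P$ and $y\in M$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $f\leq1$ and $\lambda f(\lambda)^2\leq 1$, we have $\|a\xi^\flat\|^2\leq\|af(d_\xi)\xi\|^2\leq\tau(a^*a)$, and likewise on the right. So $\xi^\flat$ is subtracial. Let $p$ be the spectral projection of $d_\xi$ for $(1,\infty)$. Then
$$\|(1-f(d_\xi))\xi\|^2=\tau\big(p\,(d_\xi^{1/2}-1)^2\big)\leq\tau\big(p\,(d_\xi-1)\big)\leq\tau\big(p\,(d_\xi-d)\big)\leq\|d_\xi-d\|_1 .$$
The same computation applies on the right, and the triangle inequality gives the bound.

(ii) For a vector $U$, write $\omega_U(a\otimes y)=\langle aUy,U\rangle$. By assumption, $\omega_\xi$ is a positive functional on $P\otimes_{\min}M^{op}$, and this C$^*$-algebra acts faithfully on the coarse bimodule. Every state on a concrete C$^*$-algebra is a weak$^*$ limit of convex combinations of vector states. Hence $\omega_\xi$ lies in the weak$^*$ closure of the convex set
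$$\mathcal{C}=\{\omega_U:\ U\text{ algebraic},\ \|U\|=\|\xi\|\}.$$
Let $\mathcal O$ be a convex weak$^*$ neighborhood of $\omega_\xi$. Then $(d_\xi,e_\xi)$ lies in the weak closure of the convex subset $\{(d_U,e_U):\omega_U\in\mathcal C\cap\mathcal O\}$ of $L^1(P)\oplus L^1(M)$, and therefore in its norm closure. This gives a net of algebraic vectors with $\omega_U\to\omega_\xi$ and $\|d_U-d_\xi\|_1+\|e_U-e_\xi\|_1\to0$. The vectors $U^\flat$ are still algebraic. By (i), they are subtracial and $\|U^\flat-U\|\to0$.
\end{proof}

The second lemma will place a vector with small $D(\zeta)$ near a subspace of matrices of small dimension. This way of using singularity is due to Voiculescu \cite{Voi96} and, in the language of bimodules, to Hayes \cite{Hay18}.

\begin{lem}\label{lem:support}
Let $\zeta$ be a vector in a $P$-$Q$-bimodule $\cL$, and let $\delta>0$. There is $\Pi\in P\odot Q^{op}$ with $\|(1-\Pi)\act\zeta\|<\delta$ and $\|\Pi\|_2^2<D(\zeta)+\delta$.
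\end{lem}

\begin{proof}
The representations of $P\odot Q^{op}$ on $\cL_s$ and on $\cL_c\oplus L^2(\cN)$ are disjoint, and the second one extends to a normal representation of $\cN$. So the bicommutant of $P\odot Q^{op}$ on $\cL_s\oplus\cL_c\oplus L^2(\cN)$ contains $1\oplus s(\zeta)\oplus s(\zeta)$. By the bicommutant theorem, applied at the vector $(\zeta_s,\zeta_c,1\otimes1)$, we can make $(\Pi\act\zeta_s,\Pi\act\zeta_c,\Pi)$ arbitrarily close to $(\zeta_s,\zeta_c,s(\zeta))$.
\end{proof}

The third lemma says that a tuple of matrices can be recovered, up to unitary conjugation, from its products with two unknown near-isometries, provided that the tuple contains the identity. Let $N'\geq N$. For a matrix $W$ of any shape, put
$$\|W\|_{(N)}:=\big(N^{-1}\Tr W^*W\big)^{1/2}.$$
An \emph{isometric pair} $(V,V')$ consists of an $N'\times N$ matrix $V$ and an $N\times N'$ matrix $V'$ with $V^*V=V'V'^*=1$.

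\begin{lem}\label{lem:matrix}
Let $\delta>0$.
\begin{enumerate}
\item[(i)] Let $T$ be $N'\times N$ and $S$ be $N\times N'$, with $\|T^*T-1\|_2\leq\delta$ and $\|SS^*-1\|_2\leq\delta$. There is an isometric pair $(V,V')$ such that $\|TXS-VXV'\|_{(N)}\leq3\delta$ for every $N\times N$ contraction $X$.
\item[(ii)] Let $X_0,\dots,X_n$ and $Y_0,\dots,Y_n$ be $N\times N$ contractions with $X_0=Y_0=1$. Suppose that $(V,V')$ and $(W,W')$ are isometric pairs with $\|VX_iV'-WY_iW'\|_{(N)}\leq\delta$ for $0\leq i\leq n$. Then there is a unitary $u$ with $\|uX_iu^*-Y_i\|_2\leq4\delta$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $N'\geq N$, we can write $T=VA$ and $S=BV'$, where $A=(T^*T)^{1/2}$, $B=(SS^*)^{1/2}$ and $(V,V')$ is an isometric pair. For $\lambda\geq0$, both $|\lambda-1|$ and $(\lambda-1)^2$ are at most $|\lambda^2-1|$. Hence $\|A-1\|_2\leq\delta$ and $\|A-1\|_4^2\leq\delta$, and the same holds for $B$. By H\"older's inequality, each of the three terms in
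$$AXB-X=(A-1)X+X(B-1)+(A-1)X(B-1)$$
has $2$-norm at most $\delta$.

(ii) Consider the $N\times N$ contractions $A=W^*V$ and $B=W'V'^*$. Multiplying the hypothesis by $W^*$ on the left and by $W'^*$ on the right gives $\|AX_iB^*-Y_i\|_2\leq\delta$. Multiplying the case $i=0$ by $V'^*$ on the right gives $\|V-WB\|_{(N)}\leq\delta$, and hence $\|A-B\|_2\leq\delta$. Write $B=u|B|$ with $u$ unitary. If $v$ is a unit eigenvector of $|B|$ with eigenvalue $\lambda\in[0,1]$, then $\|(V-WB)v\|\geq1-\lambda$. Summing the squares over an orthonormal basis of eigenvectors, we get $\|B-u\|_2\leq\delta$. Thus $\|A-u\|_2\leq2\delta$, and
\[
\|uX_iu^*-Y_i\|_2\leq\|u-A\|_2+\|u-B\|_2+\|AX_iB^*-Y_i\|_2\leq4\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Put $\zeta_i=\xi\otimes_Mx_i\eta$ and fix $\rho>0$. Lemma \ref{lem:support} provides $\Pi_0,\dots,\Pi_n\in P\odot Q^{op}$ with
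\begin{equation}\label{eq:Pi}
\sum_{i=0}^n\|(1-\Pi_i)\act\zeta_i\|^2<\eps^2,\qquad \sum_{i=0}^n\|\Pi_i\|_2^2<\sum_{i=0}^nD(\zeta_i)+\rho .
\end{equation}
We fix an expression of each $\Pi_i$ as a finite sum of elementary tensors.

\medskip
\emph{Step 1: passing to algebraic vectors.} By \eqref{eq:fusion}, the first sum in \eqref{eq:Pi} is a finite linear combination of numbers
$$\tau\big(x_i\phi_\xi(a)x_i\psi_\eta(c)\big)=\big\langle a\,\xi\,(x_i\psi_\eta(c)x_i),\xi\big\rangle=\big\langle (x_i\phi_\xi(a)x_i)\,\eta\,c,\eta\big\rangle .$$
Each is a coefficient of $\xi$ when $\eta$ is fixed, and a coefficient of $\eta$ when $\xi$ is fixed. We may therefore use Lemma \ref{lem:approx}(ii) to replace first $\xi$ and then $\eta$. We obtain subtracial algebraic vectors
$$U=\Big(\sum_j a_{\alpha j}\otimes b_{\alpha j}\Big)_\alpha,\qquad U'=\Big(\sum_j b'_{\beta j}\otimes c_{\beta j}\Big)_\beta,$$
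with $a_{\alpha j}\in P$, $b_{\alpha j},b'_{\beta j}\in M$ and $c_{\beta j}\in Q$, such that
\begin{equation}\label{eq:U}
\|U\|^2>1-2\eps^2,\quad \|U'\|^2>1-2\eps^2,\quad \sum_{i=0}^n\|(1-\Pi_i)\act(U\otimes_Mx_iU')\|^2<\eps^2 .
\end{equation}
Directly from the definitions, $e_U=\phi_U(1)$ and
\begin{equation}\label{eq:explicit}
\begin{aligned}
\phi_U(a)&=\sum_{\alpha,j,l}\tau(a_{\alpha j}^*\,a\,a_{\alpha l})\,b_{\alpha j}^*b_{\alpha l},\qquad
d_U=\sum_{\alpha,j,l}\tau(b_{\alpha j}^*b_{\alpha l})\,a_{\alpha l}a_{\alpha j}^*,\\
\psi_{U'}(c)&=\sum_{\beta,j,l}\tau(c_{\beta l}\,c\,c_{\beta j}^*)\,b'_{\beta l}(b'_{\beta j})^* .
\end{aligned}
\end{equation}

\medskip
\emph{Step 2: the Gaussian model.} Let $t=\lceil\eps^{-2}\rceil\leq2\eps^{-2}$ and $N'=tN$. Only finitely many elements $a\in P$ occur in $U$ and in the $\Pi_i$. As $P$ is Connes embeddable, we can choose for them $N'\times N'$ matrices $\hat a$ whose joint $*$-moments converge to those of the elements $a$ as $N\to\infty$. We choose $N'\times N'$ matrices $\hat c$ in the same way for the elements $c\in Q$ that occur in $U'$ and in the $\Pi_i$. Substituting them in $\Pi_i$ gives a linear operator $\hat\Pi_i$ on $\Mat_{N'}(\C)$, which is a sum of maps $W\mapsto\hat aW\hat c$. These choices are made once for each $N$, and will not depend on the microstate of $M$.

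Choose a tuple $x'$, and express all the $b_{\alpha j}$ and $b'_{\beta j}$ as linear combinations of its entries. Given $X\in\Gamma(x:x';\ell,\gamma,N)$, put $X_0=1$ and pick a tuple $X'$ as in the definition of the microstate space. The same linear combinations of the entries of $X'$ define $N\times N$ matrices $\hat b_{\alpha j}$ and $\hat b'_{\beta j}$. Let $Z_\alpha$ (of size $N'\times N$) and $Z'_\beta$ (of size $N\times N'$) be matrices all of whose entries are independent circularly symmetric complex Gaussian variables of variance $1/N'$. Set
$$T=\sum_{\alpha,j}\hat a_{\alpha j}Z_\alpha\hat b_{\alpha j},\qquad S=\sum_{\beta,j}\hat b'_{\beta j}Z'_\beta\hat c_{\beta j}.$$
These are rectangular matrix models of operator-valued circular elements, in the spirit of \cite{Shl99, HT99}. We only need their second and fourth moments.

For deterministic square matrices $A$ and $C$ of size $N'$ and $B$ of size $N$, we have $\E\,Z_\alpha^*AZ_\alpha=\tr(A)1$, $\E\,Z_\alpha BZ_\alpha^*=t^{-1}\tr(B)1$ and $\E\,Z'_\beta C(Z'_\beta)^*=\tr(C)1$. Consequently
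$$\hat\phi(A):=\E\,T^*AT,\qquad \hat d:=t\,\E\,TT^*,\qquad \hat\psi(C):=\E\,SCS^*$$
are given by the three formulas \eqref{eq:explicit}, with hats on the coefficients and with $\tr$ in place of $\tau$. Since $T$ and $S$ are independent,
\begin{equation}\label{eq:second}
\E\,\frac1N\Tr\big((TX_iS)^*A\,(TX_iS)\,C\big)=\tr\big(X_i\,\hat\phi(A)\,X_i\,\hat\psi(C)\big),
\end{equation}
which is the matrix counterpart of \eqref{eq:fusion}. Wick's formula for circularly symmetric Gaussian variables gives $\E\Tr\big((T^*T)^2\big)=\Tr\big((\E\,T^*T)^2\big)+\Tr\big((\E\,TT^*)^2\big)$, so that
\begin{equation}\label{eq:fourth}
\E\,\|T^*T-1\|_2^2=\|\hat\phi(1)-1\|_2^2+t^{-1}\|\hat d\|_2^2 .
\end{equation}
The same computation applies to $S^*$.

Consider now the number
$$R:=\E\Big[\|T^*T-1\|_2^2+\|SS^*-1\|_2^2+\sum_{i=0}^n\big\|(1-\hat\Pi_i)(TX_iS)\big\|_{(N)}^2\Big].$$
By \eqref{eq:second} and \eqref{eq:fourth}, $R$ is a polynomial, not depending on $N$, in finitely many $*$-moments of the family $(\hat a)$, of the family $(\hat c)$ and of $(X,X')$. Its value at the corresponding $*$-moments in $P$, $Q$ and $M$ is
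$$\|e_U-1\|_2^2+\frac{\|d_U\|_2^2}{t}+\|d_{U'}-1\|_2^2+\frac{\|e_{U'}\|_2^2}{t}+\sum_{i=0}^n\|(1-\Pi_i)\act(U\otimes_Mx_iU')\|^2 .$$
Since $U$ is subtracial, $\|e_U-1\|_2^2\leq\tau(1-e_U)=1-\|U\|^2$ and $\|d_U\|_2\leq1$, and similarly for $U'$. By \eqref{eq:U}, the value above is less than $7\eps^2$. Hence we can fix $\ell$ and $\gamma$ such that $R\leq9\eps^2$ for all large $N$ and all $X$ in $\Omega_N:=\Gamma(x:x';\ell,\gamma,N)$. For each such $X$, some realization of $(T,S)$ then satisfies
\begin{equation}\label{eq:realization}
\|T^*T-1\|_2\leq3\eps,\quad\|SS^*-1\|_2\leq3\eps,\quad\max_{0\leq i\leq n}\big\|(1-\hat\Pi_i)(TX_iS)\big\|_{(N)}\leq3\eps .
\end{equation}

\medskip
\emph{Step 3: counting.} Regard $\Mat_{N'}(\C)$ as a Hilbert space with norm $\|\cdot\|_{(N)}$. Let $E_i$ be the spectral subspace of the positive operator $|1-\hat\Pi_i|$ for the interval $[0,1/2]$. For every matrix $W$,
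\begin{equation}\label{eq:dist}
\dist(W,E_i)\leq2\,\|(1-\hat\Pi_i)W\|_{(N)} .
\end{equation}
For $W\in E_i$ we have $\|\hat\Pi_iW\|_{(N)}\geq\frac12\|W\|_{(N)}$. The complex dimension of $E_i$ is thus controlled by the Hilbert--Schmidt norm of the operator $\hat\Pi_i$:
\begin{equation}\label{eq:dim}
\dim E_i\leq4\|\hat\Pi_i\|_{HS}^2=4t^2N^2\big(\|\Pi_i\|_2^2+o(1)\big).
\end{equation}
Fix an $\eps$-net $F_i$ of the unit ball of $E_i$ with at most $(3/\eps)^{2\dim E_i}$ elements.

Let $X\in\Omega_N$, take $(T,S)$ as in \eqref{eq:realization}, and let $(V,V')$ be the isometric pair given by Lemma \ref{lem:matrix}(i). Then $VX_iV'$ is within $9\eps$ of $TX_iS$, which by \eqref{eq:dist} is within $6\eps$ of $E_i$. The orthogonal projection of $VX_iV'$ onto $E_i$ has norm at most $1$, so $VX_iV'$ is within $16\eps$ of a point of $F_i$. Choosing such points defines a map $\Omega_N\to F_0\times\dots\times F_n$.

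If $X$ and $Y$ have the same image, Lemma \ref{lem:matrix}(ii) applies with $\delta=32\eps$, and gives a unitary $u$ with $\max_i\|uX_iu^*-Y_i\|_2\leq128\eps$. Picking one microstate in each nonempty fiber, we get
$$\log \Cov_{128\eps}(\Omega_N)\leq2\log(3/\eps)\sum_{i=0}^n\dim E_i .$$
Together with \eqref{eq:Pi} and \eqref{eq:dim}, this yields
$$h_{128\eps}(x:M)\leq8t^2\log(3/\eps)\Big(\sum_{i=0}^nD(\zeta_i)+\rho\Big).$$
Since $t\leq2\eps^{-2}$ and $\rho$ is arbitrary, the theorem follows.
\end{proof}

\section{Infinite multiplicity via amplification}

To apply Theorem \ref{thm:estimate} we need subtracial vectors of norm close to $1$. We now construct them in the amplifications $\C^r\otimes\cH^{\oplus k}$, on which $\Mat_r(P)$, equipped with its normalized trace, acts on the left. What matters is that $k$ does not grow with $r$.

\begin{prop}\label{prop:vectors}
Let $M$ be a nonamenable II$_1$ factor, let $\cH$ be a weakly coarse $P$-$M$-bimodule on which $P$ acts faithfully, and let $0<\delta<1$. There is an integer $k$ such that, for all large $r$, the $\Mat_r(P)$-$M$-bimodule $\C^r\otimes\cH^{\oplus k}$ contains a subtracial vector of squared norm greater than $1-\delta$.
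\end{prop}

\begin{proof}
Since $P$ acts faithfully, its trace is a countable sum of vector functionals on $\cH$. Keeping finitely many terms, we find $k$ and a vector $\xi$ in $\cH_0:=\cH^{\oplus k}$ with $d_\xi\leq1$ and $\|\xi\|^2>1-\delta$. Multiplying $\xi$ on the right by a large spectral projection of $e_\xi$ preserves both properties, so we may also assume that $e_\xi$ is bounded. Put $\theta=\|\xi\|^2\leq1$ and $e^\circ=e_\xi-\theta1$, so that $\tau(e^\circ)=0$.

For vectors $\xi',\xi''\in\cH_0$ with bounded left densities, define $[\xi',\xi'']\in P$ by $\tau(a[\xi',\xi''])=\langle a\xi',\xi''\rangle$. In the $M$-$M$-bimodule $\overline{\cH_0}\otimes_P\cH_0$ we then have
\begin{equation}\label{eq:bracket}
\big\langle\,\overline{\xi'}\otimes_P\xi',\ \overline{\xi''}\otimes_P\xi''\,\big\rangle=\big\|[\xi',\xi'']\big\|_2^2 .
\end{equation}
This bimodule is weakly coarse. It has no nonzero central vector: such a vector would generate a copy of $L^2(M)$, and $L^2(M)$ is weakly coarse only if $M$ is amenable \cite{Con76}. As $M$ is a factor, it follows that the action of its unitary group by conjugation on
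$$(\overline{\cH_0}\otimes_P\cH_0)\oplus(L^2(M)\ominus\C1)$$
has no nonzero invariant vector. The element of least norm in the closed convex hull of an orbit is invariant, so this hull contains $0$. For any vectors $v$ and $w$ of this space, we therefore have $\inf_u\operatorname{Re}\langle u^*vu,w\rangle\leq0$, where $u$ runs over the unitaries of $M$.

Fix $r$ and take $v=(\sqrt r\;\overline{\xi}\otimes_P\xi,\ e^\circ)$. Choosing them one after the other, we find unitaries $u_1,\dots,u_r\in M$ with
\begin{equation}\label{eq:average}
\Big\|\sum_{j=1}^ru_j^*vu_j\Big\|^2\leq r\|v\|^2+1=r^2\|d_\xi\|_2^2+r\|e^\circ\|_2^2+1 .
\end{equation}
Let $\Xi=r^{-1/2}(\xi u_1,\dots,\xi u_r)\in\C^r\otimes\cH_0$. Then $\|\Xi\|^2=\theta$, and the densities of $\Xi$ are
$$d_\Xi=\big([\xi u_i,\xi u_j]\big)_{i,j=1}^r,\qquad e_\Xi=\theta1+\frac1r\sum_{j=1}^ru_j^*e^\circ u_j .$$
The diagonal entries of $d_\Xi$ are all equal to $d_\xi$. Since $u^*(\overline\xi\otimes_P\xi)u=\overline{\xi u}\otimes_P\xi u$, formula \eqref{eq:bracket} shows that the left-hand side of \eqref{eq:average} is
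\begin{align*}
r\sum_{i,j=1}^r\big\|[\xi u_i,\xi u_j]\big\|_2^2&+\Big\|\sum_{j=1}^ru_j^*e^\circ u_j\Big\|_2^2\\
&=r^2\Big(\|d_\xi\|_2^2+\|d_\Xi-1\otimes d_\xi\|_2^2+\|e_\Xi-\theta1\|_2^2\Big).
\end{align*}
Hence
$$\|d_\Xi-1\otimes d_\xi\|_2^2+\|e_\Xi-\theta1\|_2^2\leq\frac{\|e^\circ\|_2^2}{r}+\frac1{r^2}.$$
Both $1\otimes d_\xi$ and $\theta1$ are positive contractions, so Lemma \ref{lem:approx}(i) gives $\|\Xi^\flat-\Xi\|\to0$ as $r\to\infty$. Since $\theta>1-\delta$, the vector $\Xi^\flat$ has the required properties for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\cL=\cH\otimes_M\cK$ and $\cN=P\,\bar\otimes\,Q^{op}$, and suppose that $\cL$ does not contain $L^2(\cN)^{\oplus\infty}$. By the comparison theory of $\cN$-modules, the center-valued dimension of $\cL_c$ is then not identically infinite. So there are a nonzero central projection $z\in\cN$ and an integer $m$ such that
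\begin{equation}\label{eq:finite}
z\cL_c\ \text{ embeds in }\ L^2(\cN)^{\oplus m}.
\end{equation}
Fix $0<\eps<1$ and a tuple $x=(x_1,\dots,x_n)$ of self-adjoint elements of $M$ of norm less than $1$. We will show that $h_{128\eps}(x:M)\leq0$. This gives $h(M)\leq0$, a contradiction.

Let $\kappa>0$. The center of $\cN$ is the tensor product of the centers of $P$ and $Q$. Hence $z$ can be approximated in $L^1$ by finite sums $z'$ of mutually orthogonal projections $p\otimes q$, where $p\in P$ and $q\in Q$ are central. For a good enough approximation, $(\tau\otimes\tau)((1-z)z')<\kappa\,(\tau\otimes\tau)(z')$. One of the summands then satisfies
$$(\tau\otimes\tau)\big((1-z)(p\otimes q)\big)<\kappa\,\tau(p)\tau(q).$$
We replace $P$, $Q$, $\cH$, $\cK$ and $z$ by $Pp$, $Qq$, $p\cH$, $\cK q$ and $z(p\otimes q)$, and renormalize the traces. This replaces $\cL$ by $p\cL q$ and $\cL_c$ by $p\cL_cq$. The hypotheses of the theorem still hold, and so does \eqref{eq:finite}, with the same $m$. In addition, we now have
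$$(\tau\otimes\tau)(1-z)<\kappa .$$

Since $h(M)>0$, the factor $M$ is not amenable. We apply Proposition \ref{prop:vectors} with $\delta=\eps^2$ to $\cH$ and to the conjugate of $\cK$. It gives an integer $k$ such that, for all large $r$, there are subtracial vectors
$$\xi\in\cH':=\C^r\otimes\cH^{\oplus k},\qquad\eta\in\cK':=\cK^{\oplus k}\otimes\overline{\C^r}$$
of squared norm greater than $1-\eps^2$. The bimodules $\cH'$ and $\cK'$ are weakly coarse, and the algebras $\Mat_r(P)$ and $\Mat_r(Q)$ are Connes embeddable. Moreover,
$$\cL':=\cH'\otimes_M\cK'\cong\Mat_r(\C)\otimes\cL^{\oplus k^2},\qquad \cL'_c\cong\Mat_r(\C)\otimes\cL_c^{\oplus k^2}.$$
Put $\cN'=\Mat_r(P)\,\bar\otimes\,\Mat_r(Q)^{op}$, and view $z$ in its center. The coarse bimodule $L^2(\cN')$ is the direct sum of $r^2$ copies of $\Mat_r(\C)\otimes L^2(\cN)$. By \eqref{eq:finite}, we get $\dim_{\cN'}(z\cL'_c)\leq mk^2/r^2$. Therefore every $\zeta\in\cL'$ satisfies
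$$D(\zeta)\leq(\tau\otimes\tau)(1-z)+\dim_{\cN'}\overline{\cN'z\zeta_c}\leq\kappa+\frac{mk^2}{r^2},$$
and Theorem \ref{thm:estimate} yields
$$h_{128\eps}(x:M)\leq\frac{32\log(3/\eps)}{\eps^4}\,(n+1)\Big(\kappa+\frac{mk^2}{r^2}\Big).$$
Letting first $r\to\infty$ and then $\kappa\to0$, we obtain $h_{128\eps}(x:M)\leq0$. This proves the first assertion.

For the second one, we may take $P=Q=M$, because $M$ is Connes embeddable and a factor acts faithfully on every nonzero bimodule. All tensor powers of $\cH$ are weakly coarse. By induction on $k\geq2$, the $(k-1)$-th power is nonzero, and the first assertion applies with this power as $\cK$.
\end{proof}

\begin{rmk}\label{rmk:cartan}
Let $A$ be a Cartan subalgebra of a II$_1$ factor $M$, and let $\cH=L^2(M)\otimes_AL^2(M)$, which is weakly coarse. The $k$-th tensor power of $\cH$ is the closed span of the vectors $\zeta=u_0\otimes_A\dots\otimes_Au_k$, where the $u_j$ are unitaries normalizing $A$. With $u=u_0\cdots u_k$, we have $a\zeta=\zeta\,u^*au$ for all $a\in A$. As $A$ is diffuse, no nonzero vector of the coarse bimodule satisfies this relation. So every tensor power of $\cH$ is singular.
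\end{rmk}

We finish with the application to group representations.

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Passing to cyclic subrepresentations, we may assume that $\pi$ and $\pi'$ act on separable spaces. Let $M=L(G)$, with canonical unitaries $u_g$. A unitary representation $\sigma$ on $V_\sigma$ defines an $M$-$M$-bimodule $\cH_\sigma=V_\sigma\otimes\ell^2(G)$ by
$$u_g(v\otimes\delta_k)u_{g'}=\sigma(g)v\otimes\delta_{gkg'} .$$
It is standard that this construction preserves direct sums and weak containment, that $\cH_{\lambda_G}$ is the coarse bimodule, and that $\cH_\pi\otimes_M\cH_{\pi'}\cong\cH_{\pi\otimes\pi'}$; see \cite{Pop86, AD95}. By Theorem \ref{thm:main}, $\cH_{\pi\otimes\pi'}$ contains infinitely many copies of the coarse bimodule.

Write $\pi\otimes\pi'=\sigma_c\oplus\sigma_s$, where $\sigma_c$ is contained in $\lambda_G^{\oplus\infty}$ and $\sigma_s$ is disjoint from $\lambda_G$. Let $\Theta:\cH_{\sigma_s}\to\ell^2(G)\otimes\ell^2(G)$ be a bounded bimodular map into the coarse bimodule. Then $v\mapsto\Theta(v\otimes\delta_e)$ intertwines $\sigma_s$ with the representation $\zeta\mapsto u_g\zeta u_g^*$. The latter comes from a free action on $G\times G$, so it is a multiple of $\lambda_G$. Hence $\Theta$ vanishes on the vectors $v\otimes\delta_e$, which generate $\cH_{\sigma_s}$. This shows that $\cH_{\sigma_s}$ is singular, so the copies of the coarse bimodule all lie in $\cH_{\sigma_c}$. In particular, $\sigma_c$ is not contained in any finite multiple of $\lambda_G$. Since $L(G)$ is a II$_1$ factor, $\sigma_c\cong\lambda_G^{\oplus\infty}$.
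\end{proof}

\end{document}
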